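\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newtheorem{theo}{\rm THEOREM}
\newtheorem{lem}{\rm LEMMA}
\newcommand{\pf}{\noindent{\sl Proof.} - }

\begin{document}
\noindent Theory of Numbers/{\sl Th\'eorie des Nombres}

\begin{center}{\bf Every arithmetic progression of odd integers yields at least\\
$c\sqrt{s/\log s}$ linearly independent zeta values up to $\zeta(s)$.}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\footnotesize\noindent{\bf Abstract -} Fix an arithmetic progression of odd integers. We prove that the numbers $\zeta(k)$, with $k\le s$ in this progression, span a space of dimension at least $c\sqrt{s/\log s}$ over $\Q$. Over a number field of degree $\delta$ the dimension is at least $c\sqrt{s/(\delta\log s)}$. The constant $c>0$ depends only on the modulus.\par}

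\begin{center}{\bf Ind\'ependance lin\'eaire de valeurs de z\^eta\\ dans toute progression arithm\'etique d'entiers impairs.}\end{center}

{\footnotesize\noindent{\bf R\'esum\'e -} Les nombres $\zeta(k)$, o\`u $k\le s$ parcourt une progression arithm\'etique d'entiers impairs, engendrent sur tout corps de nombres de degr\'e $\delta$ un espace de dimension au moins $c\sqrt{s/(\delta\log s)}$, o\`u $c>0$ ne d\'epend que de la raison.\par}

\bigskip
\noindent 1 - INTRODUCTION. - The number $\zeta(3)$ is irrational by Ap\'ery's theorem [1], and Fauzan recently posted a proof for $\zeta(5)$ (see [5]). Rivoal [10] and Ball and Rivoal [2] showed that $1,\zeta(3),\zeta(5),\dots,\zeta(s)$ span a $\Q$-vector space of dimension at least $(1+o(1))\log s/(1+\log2)$. Fischler [4] raised this bound to $0.21\sqrt{s/\log s}$. For the number of irrational values in the same list, the elimination method of [6] and [7] leads to the bound $2.78\sqrt{s\log\log s/\log s}$ of [5]. These asymptotic results leave open the possibility that, say, every $\zeta(4k+1)$ with $k$ large is rational. We show that the order of growth in Fischler's theorem is attained inside each residue class separately.

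\begin{theo}
For every even integer $q\ge2$ there is a constant $c(q)>0$ such that, for every odd integer $a$, every number field $K\subset\C$ and every integer $s\ge2$,
$$
\dim_K\Bigl(K+\sum_{\substack{3\le k\le s\\ k\equiv a\ (\mathrm{mod}\ q)}}K\,\zeta(k)\Bigr)\ \ge\ c(q)\sqrt{\frac{s}{[K:\Q]\,\log s}}\,.
$$
\end{theo}

The dependence on $K$ is also better than what follows from [4], namely a factor $1/[K:\Q]$. Taking for $K$ the field generated by the $\zeta(k)$ in the sum, when they are all algebraic, we see that this field has degree at least $c(q)^2s/\log s$. Conjecturally the dimension is $s/q+O(1)$. We have not been able to prove linear growth, and for $q=2$ and $K=\Q$ we only recover the order of magnitude of [4].

In [2] and [10] the even zeta values disappear because of a symmetry $t\mapsto-t$ of the summand. To isolate a class modulo $q$ one would like to use $t\mapsto\omega t$, where $\omega=e^{2i\pi/q}$, but this map does not preserve $\Z$. We therefore work in $\nu=\varphi(q)$ variables. Put $\xi=(1,\omega,\dots,\omega^{\nu-1})$ and, for $0\le l<q$, let $b_l\in\Z^\nu$ be the vector with $b_l\cdot\xi=\omega^l$. For a large integer $N$, consider
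$$
f(z)=\sum_{i\ge1}\frac1{(i+z)^2},\qquad
F(t)=\sum_{l=0}^{q-1}\omega^{(2-a)l}f(N+b_l\cdot t),\qquad
\Pi(t)=\prod_{l=0}^{q-1}\binom{N+b_l\cdot t}{2N}^2 ,
$$
where $t\in\C^\nu$. The derivatives of $\Pi F$ in the direction $\xi$, at integer points near the origin, involve only the $\zeta(k)$ with $k\equiv a\pmod q$. Our linear forms are combinations of these derivatives. They are integrals along $q$ half-lines, so it is enough to make an auxiliary function small along these half-lines rather than on a ball of $\C^\nu$. This is why the exponent of $s$ in Theorem 1 does not depend on $q$.

Two ideas are taken from Fischler [4]: the coefficients are chosen by the box principle, and the denominators are kept polynomial in the weight. The factor $\Pi$ plays the role of the numerator in the series of [10]; compare also [9, Lemma 4.1]. The main step is a zero estimate in several variables (Lemma 6), proved with the tools of Ein and Lazarsfeld [3]. Like the one-variable arguments of [5, \S5] and [9, Lemma 4.2], it comes down to a difference equation with no rational solution. We conclude with the following special case of [4, Proposition 1].

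\medskip
\noindent LINEAR INDEPENDENCE CRITERION. {\it Let $K\subset\C$ be a number field, let $\theta_0=1,\theta_1,\dots,\theta_p$ be real, and let $M>1$ and $\tau>0$. Suppose that for every large $n$ there is a finite family of linear forms $L$ in $p+1$ variables, with coefficients in $\cO_K$, such that:
\begin{itemize}
\item[i)] all conjugates of the coefficients have modulus at most $M^n$, and $|L(\theta_0,\dots,\theta_p)|\le M^{-\tau n}$;
\item[ii)] the forms have no common zero $(x_0,\dots,x_p)\in K^{p+1}$ with $x_0\ne0$.
\end{itemize}
Then $\dim_K(K\theta_0+\dots+K\theta_p)\ge(1+\tau)/[K:\Q]$.}

\bigskip
\noindent 2 - AUXILIARY RESULTS. - In this section $K$ is a number field of degree $\delta$ containing $\omega$. We write $\|\cdot\|$ for the maximum norm and $|j|=\sum j_i$ for a multi-index $j$. Set
$$
\beta=\max_l\|b_l\|,\qquad \kappa=4q\beta,\qquad m=\kappa+2\nu+2,\qquad A=2m+2 .
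$$
These integers, and the positive constants $C_1,C_2,\dots$, depend only on $q$. The integer $r$ is large in terms of $q$ alone. The integer $n\ge r$ is large in terms of $q$, $r$ and $K$, and $o(n)$ refers to $n\to\infty$ with these fixed. We take $N=2A\beta n$, so that
$$
|b_l\cdot j|\le N/2\qquad\text{for } j\in\N^\nu,\ |j|\le An .
$$

Let $\cR(\lambda)$ be the space of polynomials in $\C[x_1,\dots,x_\nu,u]$ of total degree at most $\lambda n$ in $x$ and of degree at most $\lambda r$ in $u$. It is stable under the commuting derivations
$$
D_i=x_i\frac{\partial}{\partial x_i}+\xi_i\frac{\partial}{\partial u}\qquad(1\le i\le\nu).
$$
For $v\in\C^\nu$ put $\widehat\Phi(v)=\Phi(e^{v_1},\dots,e^{v_\nu},\xi\cdot v)$. Then $\widehat{D_i\Phi}=\partial_i\widehat\Phi$, where $\partial_i=\partial/\partial v_i$.

We pair $\Phi=\sum\Phi_{j,k}x^ju^k\in\cR(A)$ with a family $\phi=(\phi_j(z))_{|j|\le An}$ of formal power series by
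$$
\langle\Phi,\phi\rangle=\sum_{j,k}\Phi_{j,k}\,\phi_j^{(k)}(0).
$$
A function $\phi(t)$ is identified with the family $\phi_j(z)=\phi(j+z\xi)$. Note that $b_0=(1,0,\dots,0)$, and write $\phi^+_j=\phi_{j+b_0}$. Checking on monomials gives
\begin{equation}\label{adj}
\langle D_i\Phi,\phi\rangle=\langle\Phi,t_i\phi\rangle,\qquad
\langle x_1\Phi,\phi\rangle=\langle\Phi,\phi^+\rangle,\qquad
\langle\Phi,e^{v\cdot t}\rangle=\widehat\Phi(v),
\end{equation}
the second identity being for $x_1\Phi\in\cR(A)$. Finally, for $g\in\C[[z]]$ and $\Phi\in\cR(A)$, define
$$
H_j(z)=\sum_{l=0}^{q-1}\omega^{(2-a)l}\sum_{i=1}^{N+b_l\cdot j}\frac1{(i+\omega^lz)^2},
\qquad
\Lambda_g(\Phi)=\langle\Phi,\ \Pi\cdot(g-H)\rangle ,
$$
where $g$ stands for the family with all members equal to $g$.

\begin{lem}
We have $\langle\Phi,\Pi F\rangle=\Lambda_G(\Phi)$ for all $\Phi\in\cR(A)$, where
$$
G(z)=-q\sum_{k\ge3,\ k\equiv a\ (\mathrm{mod}\ q)}(k-1)\zeta(k)z^{k-2}.
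$$
\end{lem}
\pf The definition of $f$ gives $F(j+z\xi)=\sum_l\omega^{(2-a)l}f(\omega^lz)-H_j(z)$. Now $f(z)=\sum_{k\ge2}(-1)^k(k-1)\zeta(k)z^{k-2}$. The sum $\sum_l\omega^{(k-a)l}$ equals $q$ if $k\equiv a\pmod q$, in which case $k$ is odd, and vanishes otherwise.

\begin{lem}
For all $\Phi\in\cR(A)$,
$$
\Lambda_G(\Phi)=\sum_{l=0}^{q-1}\omega^{(2-a)l}\int_0^\infty\frac{w\,e^{-Nw}}{e^w-1}\,\bigl(\Pi(\partial)\widehat\Phi\bigr)(-wb_l)\,dw .
$$
\end{lem}
\pf By Lemma 1 and (\ref{adj}), $\Lambda_G(\Phi)=\langle\Pi(D)\Phi,F\rangle$. Insert the formula $f(z)=\int_0^\infty we^{-zw}(e^w-1)^{-1}dw$. Since $N+b_l\cdot j>0$, we may differentiate under the integral sign, and the last identity in (\ref{adj}) gives the result.

\medskip
Write $\binom D\alpha=\prod_i\binom{D_i}{\alpha_i}$. To a polynomial $P\in\cR(1)$ we attach the finite family
$$
\mathcal F(P)=\Bigl\{x^ju^k\binom D\alpha P\ :\ |j|\le(A-1)n,\ \ k\le(A-1)r,\ \ |\alpha|\le4n\Bigr\}\subset\cR(A).
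$$
One choice of $P$ makes $\Lambda_G$ small on the whole family. Fix a $\Z$-basis of $\cO_K$.

\begin{lem}
Let $R=\sqrt{\delta r\log r}/C_1$, with $C_1$ large enough. There is a non-zero $P\in\cR(1)$ with coefficients in $\cO_K$, whose coordinates in the fixed basis have modulus at most $r^n$, such that
$$
|\Lambda_G(\Phi)|\le e^{-Rn/3}\qquad\text{for all }\Phi\in\mathcal F(P).
$$
\end{lem}
\pf The constants in this proof do not depend on $C_1$. Once $C_1$ is fixed, $R/\log r$ is as large as we wish, because $r$ is large in terms of $q$. Put $E=4qN+4n$.

{\sl Choice of $P$.} For each $l$, complete $-b_l$ to a basis of $\C^\nu$. Let $(w,y)\in\C\times\C^{\nu-1}$ be the corresponding coordinates, so that $(w,0)$ is the point $-wb_l$. Expand
$$
\widehat P=\sum_{i,\gamma}c_{l,i,\gamma}\,w^iy^\gamma .
$$
Suppose that the coordinates of $P$ have modulus at most $r^n\le e^{Rn}$. Then $|\widehat P|\le e^{C_2Rn}$ for $|w|\le eR$ and $\|y\|\le1$, so that
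\begin{equation}\label{cauchy}
|c_{l,i,\gamma}|R^i\le e^{C_2Rn-i}.
\end{equation}
Consider the real and imaginary parts of the numbers $c_{l,i,\gamma}R^i$ with $i\le(C_2+1)Rn$ and $|\gamma|\le E$. There are at most $C_3Rn^\nu$ of them. Cutting the range of each into intervals of length $e^{-Rn}$ gives at most $\exp(C_4R^2n^{\nu+1})$ boxes. On the other hand, there are more than $\exp(\delta r(\log r)n^{\nu+1}/\nu!)$ polynomials with integer coordinates in $[0,r^n]$. If $C_1^2\ge C_4\,\nu!$, two of them lie in the same box. Let $P$ be their difference. Using (\ref{cauchy}) for the remaining indices $i$, we get
\begin{equation}\label{small}
\Bigl|\sum_{i\ge0}c_{l,i,\gamma}w^i\Bigr|\le e^{-Rn+o(n)}\qquad(|w|\le R,\ |\gamma|\le E).
\end{equation}

{\sl Estimate of the integrals.} For a polynomial $\Omega=\sum\Omega_\gamma t^\gamma$ put $[\Omega]=\sum|\Omega_\gamma|E^{|\gamma|}$. If $\deg\Omega\le E$ and $h$ is entire, Cauchy's inequalities give
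$$
|\Omega(\partial)h(v)|\le[\Omega]\max_{\|v'-v\|\le1}|h(v')| .
$$
The norm $[\,\cdot\,]$ is submultiplicative and $X^k/k!\le e^X$ for $X\ge0$. Hence $[\Pi]$ and $[\binom t\alpha]$, for $|\alpha|\le4n$, are at most $e^{C_5n}$.

Let $\Phi=x^ju^k\binom D\alpha P\in\mathcal F(P)$. Then $\Pi(\partial)\widehat\Phi=T\widehat P$, where
$$
Th=\Pi(\partial)\Bigl(e^{j\cdot v}(\xi\cdot v)^k\binom\partial\alpha h\Bigr)
$$
is a differential operator of order at most $E$. For $w\ge0$ we obtain
\begin{equation}\label{T}
|Th(-wb_l)|\le e^{C_6n+(A-1)\beta nw}\,(w+\nu)^{Ar}\max_{\|v+wb_l\|\le2}|h(v)| .
\end{equation}

Suppose first that $w\le R/2$. The value $T\widehat P(-wb_l)$ does not change if $\widehat P$ is replaced with its truncation $h=\sum_{|\gamma|\le E}\sum_ic_{l,i,\gamma}w^iy^\gamma$. On the polydisc in (\ref{T}), the first coordinate has modulus at most $R$ and $\|y\|\le C_7$. By (\ref{small}), $|h|\le e^{-Rn+C_8n}$ there.

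If $w\ge R/2$, take $h=\widehat P$. On the polydisc it is bounded by $r^ne^{\beta nw+2n+o(n)}(w+2\nu)^r$, uniformly in $w$. Moreover $e^{-Nw}e^{A\beta nw}\le e^{-nw}\le e^{-Rn/2}$.

The integral of $w(w+2\nu)^{(A+1)r}/(e^w-1)$ over $(0,\infty)$ is finite and independent of $n$. Lemma 2 therefore gives $|\Lambda_G(\Phi)|\le r^ne^{C_9n-Rn/2}\le e^{-Rn/3}$.

\medskip
We turn to the size and the denominators of the coefficients. Let $d_i={\rm lcm}(1,\dots,i)$, with $d_0=1$, and put
$$
\Delta=\prod_{i=1}^{Ar+1}d_{\lfloor2N/i\rfloor}.
$$
Chebyshev's estimate gives $\log\Delta\le C_{10}n\log r$ (compare [4, Lemma 2]).

\begin{lem}
Let $P$ be as in Lemma 3 and let $\Phi\in\mathcal F(P)$. There are $p,p_0,\dots,p_{Ar}\in\cO_K$, all of whose conjugates have modulus at most $r^{C_{11}n}$, such that for every $g=\sum g_iz^i\in\C[[z]]$,
$$
\Delta^{2q+\nu}\Lambda_g(\Phi)=p+\sum_{i=0}^{Ar}p_ig_i .
$$
\end{lem}
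\pf Call a {\sl block} a polynomial $\binom{z+b}{h}$, with integers $|b|\le2N$ and $0\le h\le2N$, or its quotient by one of its factors $z+b-i$, $0\le i<h$. The moduli of the coefficients of a block add up to at most $(4N+1)^h/h!\le e^{4N+1}$.

For $k\le Ar$, the coefficient of $z^k$ in a block is a sum of terms $Z/h!$, where $Z$ is a product of $h$ consecutive integers with at most $Ar+1$ factors omitted. Let $\ell$ be a prime. Among $h$ consecutive integers, at least $\lfloor h/\ell^e\rfloor$ are multiples of $\ell^e$. Hence
$$
v_\ell(Z/h!)\ge-\sum_{e\ge1}\min\bigl(Ar+1,\lfloor2N/\ell^e\rfloor\bigr)=-v_\ell(\Delta),
$$
and these coefficients lie in $\Delta^{-1}\Z$.

Let $|j|\le An$. For $1\le i\le N+b_l\cdot j$, the polynomial $z+i$ is one of the factors of $\binom{z+N+b_l\cdot j}{2N}$. So $\Pi(j+z\xi)$, and each of the $O(n)$ terms of $\Pi(j+z\xi)H_j(z)$, is a power of $\omega$ times a product of $2q$ blocks evaluated at points $\omega^lz$. Similarly
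$$
\binom D\alpha(x^ju^k)=x^j\prod_{i=1}^\nu\binom{j_i+\xi_i\,\partial/\partial u}{\alpha_i}u^k
$$
involves $\nu$ blocks. This proves that $p$ and the $p_i$ lie in $\cO_K$. In every embedding of $K$, their modulus is at most $\Delta^{2q+\nu}r^ne^{(2q+\nu)(4N+1)+o(n)}\le r^{C_{11}n}$.

\medskip
It remains to check condition ii) of the criterion. We use the difference equation of $F$ in the direction $b_0$. The function
$$
\rho(t)=F(t)-F(t+b_0)
$$
is rational, with a denominator of degree at most $2q\beta$. The quotient $\Pi(t+b_0)/\Pi(t)$ has numerator and denominator of degree at most $2q\beta$. So there are non-zero $U,V\in\C[t]$ of degree at most $\kappa$ such that
$$
V(t)\Pi(t+b_0)=U(t)\Pi(t)
$$
and such that $S=-U\Pi\rho$ is a polynomial, of degree at most $4qN+\kappa$. We have $H^+-H=\rho$. Thus, for any $g$, the family $\phi=\Pi\cdot(g-H)$ satisfies $V\phi^+-U\phi=S$.

Let $\eta$ be the point $(x,u)=(1,\dots,1,0)$, and put
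$$
\nabla=x_1V(D)-U(D),\qquad \sigma(\Theta)=(S(D)\Theta)(\eta).
$$
By (\ref{adj}),
\begin{equation}\label{stokes}
\Lambda_g(\nabla\Theta)=\sigma(\Theta)\qquad\text{for all }\Theta\in\cR(2m)\text{ and all }g\in\C[[z]].
\end{equation}
The right-hand side does not depend on $g$. We shall find $\Theta$ such that $\sigma(\Theta)\neq0$ and $\nabla\Theta$ lies in the span of $\mathcal F(P)$. The first step is local. Let $\cO_\eta$ be the local ring of affine space at $\eta$.

\begin{lem}
Let $I$ be an ideal of $\cO_\eta$ containing a power of the maximal ideal. There is $\theta\in\cO_\eta$ with $\nabla\theta\in I$ and $\sigma(\theta)\ne0$.
\end{lem}
\pf Otherwise $\sigma=\mu\circ\nabla$ for a linear form $\mu$ on $\cO_\eta$ vanishing on $I$. The vector fields $D_1,\dots,D_\nu,\partial/\partial u$ are the partial derivatives in the local coordinates $\log x_1,\dots,\log x_\nu,\ u-\sum\xi_i\log x_i$. So a linear form that vanishes on a power of the maximal ideal can be written in exactly one way as $\theta\mapsto(Y(D,\partial/\partial u)\theta)(\eta)$, with $Y\in\C[t,z]$. Write $\mu$ in this way. Since $Y(D,\partial/\partial u)\,x_1=x_1Y(D+b_0,\partial/\partial u)$, we get
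$$
V(t)Y(t+b_0,z)-U(t)Y(t,z)=S(t).
$$
Put $z=0$ and divide by $U\Pi$. The rational function $Y_0(t)=Y(t,0)/\Pi(t)$ satisfies
$$
Y_0(t)-Y_0(t+b_0)=\rho(t).
$$

Regard both sides as rational functions of $t_1$ over $\C(t_2,\dots,t_\nu)$, and add up the coefficients of $(t_1-i)^{-2}$, $i\in\Z$, in their partial fraction expansions. On the left the sum telescopes to $0$. On the right, only those $l$ for which $b_l$ is proportional to $b_0$ contribute, that is, those with $\omega^l\in\Q$. These are $l=0$ and $l=q/2$. Because $a$ is odd, their part of $\rho$ is
$$
\frac1{(t_1+N+1)^2}+\frac1{(t_1-N)^2}.
$$
The sum on the right is therefore $2$, a contradiction.

\medskip
To pass from $\theta$ to a polynomial of controlled degrees, we use three standard properties of multiplier ideals. Let $X$ be a smooth complex projective variety of dimension $\nu+1$ with $-K_X$ ample, and let $\cL$ be an ample line bundle. Let $Q_\alpha$ be finitely many sections of $\cL$, not all zero, and let $\fa\subset\cO_X$ be their base ideal. The multiplier ideals $\cJ_k=\cJ(\fa^k)$ satisfy, for $k\ge\nu+2$:
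\begin{itemize}
\item[(a)] $\fa^k\subset\cJ_k\subset\fa^{k-\nu}$ (Skoda's theorem; [8, Proposition 9.2.32 and Theorem 9.6.21]);
\item[(b)] $H^1(X,\cL^k\otimes\cJ_k)=0$ (Nadel vanishing; [8, Corollary 9.4.15]);
\item[(c)] every global section of $\cL^k\otimes\cJ_{\nu+2}$ has the form $\sum h_\alpha Q_\alpha$ with $h_\alpha\in H^0(X,\cL^{k-1})$ (global division; [3] and [8, Theorem 9.6.31]).
\end{itemize}
The references state (b) and (c) for adjoint bundles. They apply here because $-K_X$ is ample.

\begin{lem}
Let $P\in\cR(1)$ be non-zero and let $g\in\C[[z]]$. Then $\Lambda_g(\Phi)\ne0$ for some $\Phi\in\mathcal F(P)$.
\end{lem}
\pf {\sl Step 1: an ideal on which $\sigma$ vanishes.} Let $C_{12}$ be an integer with $\deg S+4n\le C_{12}n$. As $r$ is large,
$$
\binom{C_{12}n+\nu}{\nu}\le C_{12}^\nu\binom{n+\nu}{\nu}<\dim\cR(1).
$$
So there is a non-zero $P_0\in\cR(1)$ with $(D^\alpha P_0)(\eta)=0$ for all $|\alpha|\le C_{12}n$. Put $Q=PP_0$, and $Q_\alpha=D^\alpha Q$ for $|\alpha|\le4n$.

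Take $X=\mathbb P^\nu\times\mathbb P^1$, with affine coordinates $(x,u)$, and $\cL=\cO(2n,2r)$. Then $H^0(X,\cL^k)=\cR(2k)$. The $Q_\alpha$ are sections of $\cL$; let $\fa$ be their base ideal. By Leibniz's rule, $\eta$ is a zero of $\fa$ and $\sigma$ vanishes on the stalk $\fa_\eta$.

{\sl Step 2: $\eta$ is an isolated zero of $\fa$.} If not, all the $Q_\alpha$ vanish on an irreducible algebraic curve $\Gamma\subset(\C^*)^\nu\times\C$. The fields $D_1,\dots,D_\nu$ span the kernel of the differential form $du-\sum\xi_i\,dx_i/x_i$.

Suppose that this form vanishes identically on $\Gamma$. Taking residues gives $\sum\xi_i\,{\rm ord}(x_i)=0$ at every point of the smooth projective model of $\Gamma$. The $\xi_i$ are linearly independent over $\Q$, so the $x_i$ have neither zeros nor poles and are constant. Then $u$ is constant too, which is absurd.

Hence $\Gamma$ is transverse to the $D_i$ at some smooth point $\eta'$. The map
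$$
\Gamma\times\C^\nu\to\C^{\nu+1},\qquad ((x,u),v)\mapsto(x_1e^{v_1},\dots,x_\nu e^{v_\nu},\,u+\xi\cdot v)
$$
is then a local isomorphism at $(\eta',0)$, and the pull-back of $Q$ is $O(\|v\|^{4n+1})$. So $Q$ has multiplicity greater than $4n$ at $\eta'$. This is impossible, since $Q$ is non-zero and has total degree at most $2n+2r\le4n$.

{\sl Step 3: interpolation.} By Step 2, Lemma 5 applies to $I=\fa_\eta^{\nu+2}$; let $\theta$ be the germ it provides. By (b), the map
$$
H^0(X,\cL^m)\longrightarrow H^0(X,\cL^m\otimes\cO_X/\cJ_m)
$$
is onto. By (a), $\eta$ is an isolated point of the support of $\cO_X/\cJ_m$, and $\cJ_m\subset\fa^{m-\nu}=\fa^{\kappa+\nu+2}$. So there is $\Theta\in\cR(2m)$ such that
$$
\Theta-\theta\in\fa_\eta^{\kappa+\nu+2},\qquad\text{and }\Theta\text{ is a section of }\cL^m\otimes\fa^{\kappa+\nu+2}\text{ on }X\setminus\{\eta\}.
$$
By Step 1, $\sigma(\Theta)=\sigma(\theta)\ne0$.

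{\sl Step 4: division.} In homogeneous coordinates $(x_0:\dots:x_\nu)$ and $(u_0:u_1)$, we have $D_i=x_i\,\partial/\partial x_i+\xi_iu_0\,\partial/\partial u_1$. This derivation preserves bidegrees. It therefore acts on the sheaf $\cL^m$ over the whole of $X$, and by Leibniz's rule it maps $\cL^m\otimes\fa^k$ into $\cL^m\otimes\fa^{k-1}$. Viewing the polynomials $x_1$ and $1$ as sections of $\cL$, we see that $\nabla$ maps $\cL^m\otimes\fa^{\kappa+\nu+2}$ into $\cL^{m+1}\otimes\fa^{\nu+2}$.

As $\nabla\theta\in\fa_\eta^{\nu+2}$, it follows that $\nabla\Theta$ is a global section of $\cL^{m+1}\otimes\fa^{\nu+2}$. By (a) and (c),
$$
\nabla\Theta=\sum_{|\alpha|\le4n}h_\alpha\,D^\alpha(PP_0)\qquad\text{with }h_\alpha\in\cR(2m).
$$
Expanding the derivatives, we can write $\nabla\Theta$ as a combination of the $D^\alpha P$, $|\alpha|\le4n$, with coefficients in $\cR(2m+1)=\cR(A-1)$. The operators $\binom D\alpha$ with $|\alpha|\le4n$ have the same span as the $D^\alpha$ with $|\alpha|\le 4n$. Thus $\nabla\Theta$ lies in the $\C$-span of $\mathcal F(P)$. By (\ref{stokes}), $\Lambda_g(\nabla\Theta)=\sigma(\Theta)\neq0$, which proves the lemma.

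\bigskip
\noindent 3 - PROOF OF THEOREM 1. - Let $d$ be the dimension to be bounded. Replacing $K$ with $K(\omega)$ does not increase $d$ and multiplies the degree by at most $q$. We may therefore assume that $\omega\in K$; put $\delta=[K:\Q]$. Since $d\ge1$, we may also assume that $s$ is large in terms of $q$, at the cost of decreasing $c(q)$.

Take $r=\lfloor(s-2)/A\rfloor$ and write $G=\sum G_iz^i$. By Lemma 1, each of the real numbers $G_0,\dots,G_{Ar}$ is either zero or an integer multiple of some $\zeta(k)$ with $3\le k\le s$ and $k\equiv a\pmod q$. For every large $n$, choose $P$ by Lemma 3. Lemma 4 attaches to each $\Phi\in\mathcal F(P)$ a linear form with coefficients $p,p_0,\dots,p_{Ar}\in\cO_K$, whose conjugates are bounded by $M^n$ with $M=r^{C_{11}}$. As $R/\log r$ is large,
$$
\Bigl|p+\sum_{i=0}^{Ar}p_iG_i\Bigr|=\Delta^{2q+\nu}|\Lambda_G(\Phi)|\le e^{(2q+\nu)C_{10}n\log r-Rn/3}\le e^{-Rn/4}.
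$$
So condition i) of the criterion holds for the numbers $1,G_0,\dots,G_{Ar}$, with $\tau=R/(4C_{11}\log r)$.

A common zero of these forms with non-zero first coordinate could be scaled to $(1,g_0,\dots,g_{Ar})$. Then $\Lambda_g$ would vanish on $\mathcal F(P)$ for $g=\sum_{i\le Ar}g_iz^i$, contrary to Lemma 6. So condition ii) holds as well, and
$$
d\ \ge\ \frac\tau\delta\ =\ \frac1{4C_1C_{11}}\sqrt{\frac r{\delta\log r}}\ \ge\ c(q)\sqrt{\frac s{\delta\log s}}\,.
$$
This is Theorem 1.

\bigskip
\centerline{\bf References}
\medskip
{\small\noindent
[1] R. Ap\'ery, \textit{Irrationalit\'e de $\zeta(2)$ et $\zeta(3)$}, Ast\'erisque \textbf{61}, 11--13 (1979).\\{}
[2] K. Ball and T. Rivoal, \textit{Irrationalit\'e d'une infinit\'e de valeurs de la fonction z\^eta aux entiers impairs}, Invent. Math. \textbf{146}, 193--207 (2001).\\{}
[3] L. Ein and R. Lazarsfeld, \textit{A geometric effective Nullstellensatz}, Invent. Math. \textbf{137}, 427--448 (1999).\\{}
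[4] S. Fischler, \textit{Linear independence of odd zeta values using Siegel's lemma}, arXiv:2109.10136.\\{}
[5] S. Fischler, L. Lai, J. Sprang and W. Zudilin, \textit{Many more odd zeta values are irrational}, arXiv:2611.16156.\\{}
[6] S. Fischler, J. Sprang and W. Zudilin, \textit{Many odd zeta values are irrational}, Compositio Math. \textbf{155}, 938--952 (2019).\\{}
[7] L. Lai and P. Yu, \textit{A note on the number of irrational odd zeta values}, Compositio Math. \textbf{156}, 1699--1717 (2020).\\{}
[8] R. Lazarsfeld, \textit{Positivity in Algebraic Geometry II}, Ergeb. Math. Grenzgeb. (3) \textbf{49}, Springer, Berlin, 2004.\\{}
[9] J. Li, \textit{Dimension and irrationality in Chowla--Milnor spaces}, arXiv:2612.44802.\\{}
[10] T. Rivoal, \textit{La fonction z\^eta de Riemann prend une infinit\'e de valeurs irrationnelles aux entiers impairs}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{331}, 267--270 (2000).\par}

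\end{document}
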